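\documentclass[a4paper,10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\impart}{Im}
\renewcommand{\Im}{\impart}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{\textbf{Convexity and absence of embedded eigenvalues of
fourth-order operators with complex potentials}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

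\begin{abstract}
\noindent
We determine, in every dimension $d\geq2$, which homogeneous elliptic operators
of order four acquire embedded eigenvalues under exponentially decaying
potentials: exactly those whose Fermi surface has everywhere positive curvature.
For almost every non-convex symbol we prove the full analogue of Kato's theorem:
no bounded complex potential of order $o(|x|^{-1})$ creates a positive eigenvalue.
Neither smallness nor repulsivity is assumed, and the decay rate is optimal.
Uniform resolvent estimates for large potentials follow.
\end{abstract}

\section{Introduction}
The subject of this paper is the point spectrum of the fourth-order operators
\begin{equation}\label{eq:H}
 H_V:=P(D)+V \qquad\text{in}\quad L^2(\R^d),\qquad d\geq2,
\end{equation}
with domain $H^4(\R^d)$. Throughout, $D:=-i\nabla$, the symbol $P$ is a real
homogeneous polynomial of degree four, positive on $\R^d\setminus\{0\}$, and
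$V\colon\R^d\to\C$ is bounded and measurable. The bilaplacian corresponds to
$P(\xi)=|\xi|^4$. For $d=2$, a general $P$ describes an anisotropic plate.

\medskip
The spectrum of $H_0$ is $[0,\infty)$, so positive eigenvalues created by a
decaying potential are \emph{embedded} in the essential spectrum. For the
Laplacian they are excluded by Kato's theorem~\cite{Kato59} as soon as
\begin{equation}\label{eq:Kato}
 V(x)=o(|x|^{-1}),\qquad |x|\to\infty,
\end{equation}
whatever the size of $V$ (see~\cite{FH,IJ,KT} for later developments). For the
bilaplacian this is false, even for real $V\in C_0^\infty(\R^d)$
\cite{HS1,FSWY}. The absence of positive eigenvalues has therefore become a
standing hypothesis in the dispersive theory of higher-order operators
\cite{FSWY,MY}, and Feng, Soffer, Wu and Yao~\cite[Sec.~1.1]{FSWY} ask for
effective criteria for it.

The criteria known to us restrict the potential severely. Virial arguments
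apply to \emph{repulsive} potentials~\cite{FSWY}. Cossetti, Fanelli and
Krej\v{c}i\v{r}\'ik~\cite{CFK}, whose work is our starting point, treat
\emph{small} complex perturbations of $\Delta^2$ in dimensions $d\geq5$ by the
method of multipliers, and obtain uniform resolvent estimates as well. Theorems
of Rellich type~\cite{Hor73} handle \emph{compactly supported} potentials when
$P-\lambda$ is irreducible.

\medskip
We ask instead for which \emph{symbols} Kato's theorem is true. It turns out that
its failure for the bilaplacian is not caused by the order of the operator alone.
The deciding factor is the shape of the Fermi surface and of the body it bounds,
\[
 \cS:=\{\xi\in\R^d: P(\xi)=1\},\qquad \cB:=\{\xi\in\R^d:P(\xi)\leq1\}.
\]

\subsection{The main results}
We say that $V$ \emph{decays exponentially} if $|V(x)|\leq Ce^{-\delta|x|}$ for
some $C,\delta>0$. For this class we have a complete classification.

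\begin{theorem}[Dichotomy]\label{thm:dich}
Let $d\geq2$. The following statements are equivalent.
\begin{enumerate}
\item[\textup{(i)}] The Gaussian curvature of $\cS$ vanishes at some point.
\item[\textup{(ii)}] $\sigma_{\mathrm p}(H_V)\cap(0,\infty)=\varnothing$ for every
exponentially decaying $V\colon\R^d\to\C$.
\item[\textup{(iii)}] $\sigma_{\mathrm p}(H_V)\cap(0,\infty)=\varnothing$ for every
smooth exponentially decaying $V\colon\R^d\to\R$.
\end{enumerate}
\end{theorem}

Condition (i) holds in particular when $\cB$ is not convex. In that case we reach
Kato's decay rate, provided that $P$ is \emph{non-singular}:
\begin{equation}\label{eq:ns}
 \nabla P(\zeta)\neq0\qquad\text{for all }\zeta\in\C^d\setminus\{0\}.
\end{equation}
This condition fails only on a proper algebraic subset of the space of symbols.

\begin{theorem}[Kato's theorem for non-convex symbols]\label{thm:kato}
Let $d\geq2$. Suppose that $\cB$ is not convex and that \eqref{eq:ns} holds. Then
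\[
 \sigma_{\mathrm p}(H_V)\cap(0,\infty)=\varnothing
\]
for every bounded $V\colon\R^d\to\C$ satisfying \eqref{eq:Kato}.
\end{theorem}

To our knowledge, these are the first homogeneous elliptic operators of order
greater than two for which Kato's theorem is known to hold.

\begin{remark}
Consider $P_b(\xi)=\sum_j\xi_j^4+b\sum_{j<k}\xi_j^2\xi_k^2$. In every dimension
$d\geq2$, Theorem~\ref{thm:kato} applies for small $b<0$, while embedded
eigenvalues occur for small $b>0$. For $d=2$ this is the orthotropic plate, which
is elliptic for $b>-2$, and
\[
 \det P_b''=24b(\xi_1^4+\xi_2^4)+(144-12b^2)\xi_1^2\xi_2^2 .
\]
Thus exponentially decaying potentials can create positive eigenvalues exactly
when $0<b<6$, and Kato's theorem holds when $b\notin[0,6]$. The bilaplacian is
the case $b=2$.
\end{remark}

\begin{remark}
For no symbol can $o$ be replaced by $O$ in \eqref{eq:Kato}. This is seen as
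in~\cite{IJ,Cuenin}. Take $\xi_0\in\cS$ and coordinates $x=(x_1,x')$ with
$\nabla P(\xi_0)$ parallel to the first axis. Put
$\varrho:=(1+x_1^2+|x'|^4)^{1/2}$ and $u:=e^{i\xi_0\cdot x}\varrho^{-d}$. Since
$|\partial_1^j\partial_{x'}^\alpha\varrho^{-d}|\leq C\varrho^{-d-j-|\alpha|/2}$,
the potential $V:=(u-P(D)u)/u$ is $O(|x|^{-1})$, and $H_Vu=u$.
\end{remark}

\begin{remark}
Two classes of symbols are covered by Theorem~\ref{thm:dich} but left open for
the decay \eqref{eq:Kato}: the non-convex ones violating \eqref{eq:ns}, and the
convex ones with a point of zero curvature. Both have Lebesgue measure zero (the
second lies in the boundary of the cone of convex forms). For all other symbols,
\emph{Kato's theorem holds if and only if $\cB$ is not convex}.
\end{remark}

Behind both theorems is the fact that embedded eigenfunctions can decay in only
one way. Following Herbst and Skibsted~\cite{HS2}, we associate with
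$u\in L^2(\R^d)$ the set
\[
 \cE(u):=\{\eta\in\R^d: e^{\eta\cdot x}u\in L^2(\R^d)\},
\]
which is convex by H\"older's inequality.

\begin{theorem}[Exact decay rates]\label{thm:decay}
Let $d\geq2$, $\lambda>0$ and $H_Vu=\lambda u$ with $0\neq u\in H^4(\R^d)$.
Suppose that
\begin{itemize}
\item either $V$ decays exponentially,
\item or $V$ satisfies \eqref{eq:Kato} and $P$ satisfies \eqref{eq:ns}.
\end{itemize}
Then $\overline{\cE(u)}=\{\eta\in\R^d:P(\eta)\leq\lambda\}$. In particular, $\cB$
is convex.
\end{theorem}

\subsection{The main ideas}
By scaling, it is enough to consider $\lambda=1$. The complex Fermi variety
\[
 \Sigma:=\{\zeta\in\C^d:P(\zeta)=1\}
\]
contains $\cS$, which carries the propagating waves, and also $i\cS$, which
carries evanescent ones. For the bilaplacian these belong to the two factors of
$\Delta^2-1=(\Delta+1)(\Delta-1)$, a decomposition used in~\cite{CFK}, and the
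known embedded eigenfunctions come from the second factor. In general there is no
factorisation, and $\Sigma$ contains many other evanescent waves.

We follow the scheme of Froese and Herbst~\cite{FH} in the anisotropic form due to
Herbst and Skibsted~\cite{HS1,HS2}. They proved that over each boundary point of
$\cE(u)$ lies a point of $\Sigma$ with a real normal. They also observed
\cite[Rem.~3.5]{HS2} that no eigenfunction can exist if no convex set is
compatible with this condition. Our task is to find the compatible sets, and this
takes three steps.

First, we supplement their condition by a second-order one, which we call
\emph{stability}. Second, we prove an inequality special to quartics: at a stable
point $\zeta\notin i\cS$, the real normal makes a definite angle with
$\nabla P(\Im\zeta)$. Third, we inflate $\cB$ inside $\cE(u)$ until it touches the
boundary. Near a point of contact that angle is small, so only points of $i\cS$
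can occur there. The contact set is therefore open and closed, and it must be all
of $\cS$.

\subsection{More on self-adjoint perturbations}
The implication (iii)$\Rightarrow$(i) of Theorem~\ref{thm:dich} is contained in
the following result.

\begin{theorem}[Embedded eigenvalues: self-adjoint]\label{thm:exist}
Let $d\geq2$ and suppose that the Gaussian curvature of $\cS$ vanishes nowhere.
For every $\lambda>0$ there is a smooth exponentially decaying
$V\colon\R^d\to\R$ such that $\lambda$ is an eigenvalue of $H_V$, with a strictly
positive eigenfunction.
\end{theorem}

\begin{remark}
Under \eqref{eq:ns} the polynomial $P-\lambda$ is irreducible, since it defines a
smooth projective hypersurface. Irreducibility thus gives no protection against
exponentially decaying potentials.
\end{remark}

For non-convex symbols we obtain the resolvent estimate of~\cite{CFK} with large
potentials. We write $r(x):=|x|$.

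\begin{theorem}[Uniform resolvent estimates: self-adjoint]\label{thm:res}
Let $d\geq5$ and let $P$ be as in Theorem~\ref{thm:kato}. Suppose that $V$ is real
and bounded, that $V(x)=o(|x|^{-4})$ at infinity, and that $H_V\geq cH_0$ for some
$c>0$ (for instance, $V\geq0$). Then
\begin{equation}\label{eq:res}
 \Lambda:=\sup_{z\in\C\setminus[0,\infty)}
 \|r^{-2}(H_V-z)^{-1}r^{-2}\|_{L^2(\R^d)\to L^2(\R^d)}<\infty .
\end{equation}
If $W\colon\R^d\to\C$ satisfies $|W|\leq ar^{-4}$ with $a<1/\Lambda$, then the
form sum $H_V+W$ is similar to $H_V$, has spectrum $[0,\infty)$ and has no
eigenvalues.
\end{theorem}

\subsection{Organisation of the paper}
Section~\ref{sec:pairs} contains the inequality for quartics and its geometric
consequence. Theorems~\ref{thm:exist} and~\ref{thm:res} are proved in
Section~\ref{sec:sa}. Section~\ref{sec:nsa} contains the proofs of
Theorems~\ref{thm:dich}--\ref{thm:decay}; it does not use Theorem~\ref{thm:res}.

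\section{Critical pairs}\label{sec:pairs}
The dot product on $\C^d$ is bilinear, $P''(\zeta)[\cdot,\cdot]$ is the Hessian
form, $\|\cdot\|$ is the $L^2$ norm or the corresponding operator norm, and
$\jp{x}:=(1+|x|^2)^{1/2}$. Euler's identity gives $\zeta\cdot\nabla P(\zeta)=4$ on
$\Sigma$, so $\Sigma$ is a complex manifold. By ellipticity, for every $M$ there
is $R$ such that
\begin{equation}\label{eq:ell}
 |P(\xi+i\eta)-1|\geq1\qquad\text{for real } \xi,\eta \text{ with }
 |\eta|\leq M,\ |\xi|\geq R .
\end{equation}

We call $(\zeta,\omega)\in\Sigma\times\Sph$ a \emph{critical pair} if
$\nabla P(\zeta)\in\C\omega$. By Euler's identity this means that
\begin{equation}\label{eq:crit}
 \kappa\,\nabla P(\zeta)=4\omega,\qquad \kappa:=\omega\cdot\zeta .
\end{equation}
A critical pair is \emph{stable} if
\begin{equation}\label{eq:stable}
 \Im\big(\kappa\,P''(\zeta)[v,v]\big)\leq0
 \qquad\text{for all }v\in\omega^\perp\subset\R^d .
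\end{equation}
Let $\cK\subset\R^d$ be closed and convex, with $0$ in its interior. A critical
pair is \emph{attached to $\cK$ at} $\eta\in\partial\cK$ if $\Im\zeta=\eta$ and
$\omega$ is an outer normal there, that is, $\omega\cdot(\eta'-\eta)\leq0$ for all
$\eta'\in\cK$. In this case $\Im\kappa=\omega\cdot\eta>0$.

The next lemma is the heart of the paper.

\begin{lemma}\label{lem:tilt}
Let $(\zeta,\omega)$ be a stable critical pair with $\Im\kappa>0$, and let
$\eta:=\Im\zeta$. Then either $\zeta=i\eta$ and $P(\eta)=1$, or there is
$v\in\omega^\perp\setminus\{0\}$ such that
\begin{equation}\label{eq:tilt}
 |\nabla P(\eta)\cdot v|\geq\tfrac13\,P(\eta)^{3/4}P(v)^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\kappa=h(\tau+i)$ with $h>0$, $\tau\in\R$, and $\zeta=\kappa(a+iv)$ with
$a,v\in\R^d$. Then
\[
 \omega\cdot a=1,\qquad\omega\cdot v=0,\qquad \eta=h(a+\tau v).
\]
If $v=0$, then $\kappa^4=1/P(a)>0$. Since $\Im\kappa>0$, this forces $\kappa=ih$,
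and the first alternative holds.

Let $v\neq0$. The function $F(s):=P(a+sv)/P(v)$ is a monic real quartic, positive
on $\R$. By \eqref{eq:crit} we have $F'(i)=0$. Hence, for some $\beta\in\R$,
\begin{equation}\label{eq:F}
 F'(s)=4(s^2+1)(s-\beta),\qquad
 F(s)=s^4-\tfrac43\beta s^3+2s^2-4\beta s+F(0).
\end{equation}
In particular $F(i)=F(0)-1-\frac83i\beta$. On the other hand, $P(\zeta)=1$ gives
$F(i)=\kappa^{-4}/P(v)=\mu(\tau-i)^4$ with some $\mu>0$. Comparing the two
expressions and writing $y:=\tau^2$, we find
\begin{equation}\label{eq:beta}
 \beta=\tfrac32\mu\tau(y-1),\qquad F(0)=1+\mu(y^2-6y+1).
\end{equation}

We claim that $|\tau|>1/10$. Since $F''(i)=-8(1+i\beta)$ and
$\kappa P''(\zeta)[v,v]=\kappa^3P(v)F''(i)$, stability yields
$\Im\big((\tau+i)^3(1+i\beta)\big)\geq0$. By \eqref{eq:beta} this reads
\[
 \tfrac32\mu y(1-y)(3-y)\geq1-3y .
\]
Suppose that $y\leq1/100$. Then $\frac92\mu y\geq0.97$, so $\mu y\geq1/5$ and
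$\mu\geq20$. It follows that $\beta^2=\frac94\mu^2y(1-y)^2\geq\frac25\mu$, while
$F(0)\leq1+\mu$. Therefore
\[
 F(\beta)=F(0)-2\beta^2-\tfrac13\beta^4\leq1+\tfrac15\mu-\tfrac4{75}\mu^2<0,
\]
which contradicts the positivity of $F$. The claim is proved.

Now put $G:=1+\mu(1-2y)$. Substituting \eqref{eq:beta} in \eqref{eq:F} gives
\[
 F(\tau)=(1+y)^2G,\qquad F'(\tau)=\tau(1+y)(3G+1+3\mu).
\]
The first identity shows that $G>0$, and then $3G+1\geq4G^{3/4}$. Consequently
\[
 |F'(\tau)|\geq\frac{4|\tau|}{\sqrt{1+\tau^2}}\,F(\tau)^{3/4}
 \geq\frac4{\sqrt{101}}\,F(\tau)^{3/4}.
\]
As $\nabla P(\eta)\cdot v=h^3P(v)F'(\tau)$ and $P(\eta)=h^4P(v)F(\tau)$, this
implies \eqref{eq:tilt}.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $\cK\neq\R^d$ be a closed convex set with $0$ in its interior. If a stable
critical pair is attached to $\cK$ at every boundary point, then $\cK=\cB$.
\end{proposition}

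\begin{proof}
The function $P$ attains its minimum $c>0$ on the non-empty closed set
$\partial\cK$, and $\{P\leq c\}\subset\cK$. Let $T:=\partial\cK\cap\{P=c\}$ and
$\eta_0\in T$. The only outer unit normal of $\cK$ at $\eta_0$ is
$\nabla P(\eta_0)/|\nabla P(\eta_0)|$. Limits of outer normals are outer normals.
Hence, if $\eta\in\partial\cK$ is close to $\eta_0$, every outer unit normal
$\omega$ at $\eta$ is close to $\nabla P(\eta)/|\nabla P(\eta)|$, and
\eqref{eq:tilt} fails for all $v\in\omega^\perp\setminus\{0\}$. By
Lemma~\ref{lem:tilt}, $P(\eta)=1$. Thus $c=1$ and $T$ is open in $\partial\cK$.

Let $N$ be the Minkowski functional of $\cK$. It is continuous, and
$\partial\cK=\{N=1\}$. If $\eta\in\cS$ is close to a point of $T$, then so is
$\eta/N(\eta)\in\partial\cK$. The latter point then lies in $T\subset\cS$, so
$N(\eta)=1$. Thus $T$ is open and closed in $\cS$, which is connected because
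$d\geq2$. We conclude that $T=\cS$, that is, $N=P^{1/4}$.
\end{proof}

\section{Self-adjoint setting}\label{sec:sa}

\subsection{Embedded eigenvalues: Proof of Theorem~\ref{thm:exist}}
As in~\cite{HS1,FSWY}, we construct a positive function $u$ and read off the
potential from the equation. Since exact decaying solutions near infinity need
not exist, we construct one with an exponentially small relative error.

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
We may take $\lambda=1$. The second fundamental form of $\cS$ at $\eta$ is the
restriction of $P''(\eta)/|\nabla P(\eta)|$ to $\nabla P(\eta)^\perp$. It is
positive definite at a point farthest from the origin, and hence everywhere, by
connectedness. So the Gauss map has a smooth inverse
$\Sph\ni\omega\mapsto\eta(\omega)\in\cS$. We denote the second fundamental form at
$\eta(\omega)$ by $A_\omega$ and put $h(x):=x\cdot\eta(x/|x|)$. Then
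$h(x)\geq c|x|$.

For small $\xi\in\omega^\perp$, the implicit function theorem gives a unique small
$t=t(\xi,\omega)\in\C$ with
\[
 \Psi_\omega(\xi):=i\eta(\omega)+\xi+t\,\omega\in\Sigma .
\]
It is smooth, and $t=\frac i2A_\omega[\xi,\xi]+O(|\xi|^3)$. Fix $\varepsilon>0$
such that $\Im t\geq c|\xi|^2$ for $|\xi|\leq2\varepsilon$ and all $\omega$. Let
$\chi$ be a smooth real radial function, equal to $1$ for
$|\xi|\leq\varepsilon/2$ and to $0$ for $|\xi|\geq\varepsilon$. Define
\[
 U(x,\omega):=\int_{\omega^\perp}
 \frac{\chi(\xi)\,e^{i\Psi_\omega(\xi)\cdot x}}
 {i\,\omega\cdot\nabla P(\Psi_\omega(\xi))}\,d\xi,
 \qquad u_\infty(x):=U(x,x/|x|).
\]
For fixed $\omega$ we have $(P(D_x)-1)U=0$. Uniqueness of $t$ gives
$\Psi_\omega(-\xi)=-\overline{\Psi_\omega(\xi)}$, so $U$ is real. For
$\omega=x/|x|$,
\begin{equation}\label{eq:phase}
 e^{i\Psi_\omega(\xi)\cdot x}=e^{-h(x)}e^{i|x|t(\xi,\omega)} .
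\end{equation}
Rescaling $\xi$ by $|x|^{-1/2}$ and using dominated convergence, we obtain,
uniformly in $\omega$,
\begin{equation}\label{eq:asy}
 u_\infty(x)=e^{-h(x)}|x|^{-\frac{d-1}2}
 \left(\frac{(2\pi)^{\frac{d-1}2}}{|\nabla P(\eta(\omega))|\sqrt{\det A_\omega}}
 +o(1)\right),\qquad |x|\to\infty .
\end{equation}

Next we show that $U$ hardly depends on $\omega$. Let $\Theta$ be the Leray form
of $\Sigma$, determined by $dP\wedge\Theta=d\zeta_1\wedge\dots\wedge d\zeta_d$.
The form $\alpha_x:=-ie^{i\zeta\cdot x}\Theta$ is holomorphic of top degree on
$\Sigma$, hence closed. With $\omega^\perp$ oriented by $\omega$, we have
\[
 U(x,\omega)=\int_{\omega^\perp}\chi\,\Psi_\omega^*\alpha_x .
\]
Take local coordinates $\theta$ on $\Sph$ and identify $\omega^\perp$ with
$\R^{d-1}$ by a smooth oriented orthonormal frame, so that $\chi$ does not depend
on $\theta$. By Cartan's formula,
$\partial_{\theta_j}\Psi^*\alpha_x=d\,\Psi^*(\iota_{\partial_{\theta_j}\Psi}\alpha_x)$.
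Stokes' theorem moves the exterior derivative onto $\chi$, whence
\[
 \partial_{\theta_j}U(x,\omega)
 =\int_{\varepsilon/2\leq|\xi|\leq\varepsilon}
 e^{i\Psi_\omega(\xi)\cdot x}g_j(\xi,\theta)\,d\xi
\]
with smooth $g_j$ independent of $x$. Further differentiations in $x$ or $\theta$
produce only powers of $x$. By \eqref{eq:phase}, there is $\delta>0$ such that
every derivative of $U$ involving at least one $\partial_{\theta_j}$ is
$O(e^{-h(x)-2\delta|x|})$ at $\omega=x/|x|$. The chain rule now gives
\begin{equation}\label{eq:error}
 (P(D)-1)u_\infty=O(e^{-h(x)-2\delta|x|}),\qquad |x|\to\infty .
\end{equation}

By \eqref{eq:asy}, $u_\infty>0$ outside some closed ball. Choose
$\phi\in C_0^\infty(\R^d)$ with $0\leq\phi\leq1$ and $\phi=1$ near that ball, and
put
\[
 u:=\phi+(1-\phi)u_\infty>0,\qquad V:=\frac{u-P(D)u}{u}.
\]
Then $V$ is real and smooth, and $V=O(e^{-\delta|x|})$ by \eqref{eq:asy} and
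\eqref{eq:error}. Finally $u\in L^2$ and $P(D)u=(1-V)u\in L^2$, so $u\in H^4$ and
$H_Vu=u$.
\end{proof}

\subsection{Resolvent estimates: Proof of Theorem~\ref{thm:res}}
Write $R_V(z):=(H_V-z)^{-1}$. We use the limiting absorption principle
\cite{Agmon}, \cite[Ch.~XIV]{Hor} in the following form. If $V$ is real, bounded
and $O(|x|^{-1-\varepsilon})$, and if $\lambda>0$ is not an eigenvalue of $H_V$,
then $\|\jp{x}^{-1}R_V(z)\jp{x}^{-1}\|$ is bounded for non-real $z$ near
$\lambda$. We also use Rellich's inequality, which says that $r^{-2}H_0^{-1/2}$ is
bounded for $d\geq5$.

\begin{lemma}\label{lem:free}
Let $d\geq5$. The norm $\|r^{-2}R_0(z)r^{-2}\|$ is bounded for
$z\in\C\setminus[0,\infty)$. For every ball $B$, the operator $1_BR_0(z)1_B$ tends
in norm to $0$ as $|z|\to\infty$, and to $1_BH_0^{-1}1_B$ as $z\to0$.
\end{lemma}

\begin{proof}
Let $k:=|z|^{1/4}$ and $\chi_k:=\chi(D/k)$, where $\chi\in C_0^\infty$,
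$0\leq\chi\leq1$ and $\chi=1$ on $\{P\leq2\}$. We split
$R_0=(1-\chi_k^2)R_0+\chi_kR_0\chi_k$.

The symbol of the first term is bounded by $\min\{2/P,k^{-4}\}$. As $k\to0$, it
tends to $1/P$ in $L^1(\{|\xi|<1\})$ and uniformly on $\{|\xi|\geq1\}$. Hence this
term has all the asserted properties.

For the second term, limiting absorption and scaling give
$\|\jp{kx}^{-1}R_0(z)\jp{kx}^{-1}\|\leq Ck^{-4}$. Since $\chi(D)$ has a Schwartz
kernel, $T_k:=\chi_k\jp{kx}$ satisfies
\[
 |T_kf(x)|\leq Ck^{d/2}\jp{kx}\|f\|,\qquad\|\jp{kx}^{-1}T_k\|\leq C .
\]
Using the first bound for $|x|\leq1/k$ and the second elsewhere, we get
$\|r^{-2}T_k\|\leq Ck^2$. The same bounds give
$\|1_BT_k\|\leq C_B\min\{k^{d/2},k\}$. Therefore
\[
 \|r^{-2}\chi_kR_0\chi_kr^{-2}\|\leq C,\qquad
 \|1_B\chi_kR_0\chi_k1_B\|\leq C_B\min\{k^{d-4},k^{-2}\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Put $v_1:=|V|^{1/2}$, $v_2:=v_1\sgn V$ and $K(z):=v_1R_0(z)v_2$. The function
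$r^2v_1$ is bounded and vanishes at infinity. By Lemma~\ref{lem:free},
$K(z)\to0$ as $|z|\to\infty$ and $K(z)\to XY$ as $z\to0$, where
$X:=v_1H_0^{-1/2}$ and $Y:=(v_2H_0^{-1/2})^*$. The hypothesis $H_V\geq cH_0$ means
that $1+YX\geq c$, so $1+XY$ is invertible. The identity
\[
 R_V=R_0-R_0v_2(1+K)^{-1}v_1R_0
\]
thus gives the required bound for small and for large $|z|$.

By Theorem~\ref{thm:kato}, $H_V$ has no positive eigenvalues. Since $H_V\geq0$,
limiting absorption shows that $\jp{x}^{-1}R_V(z)\jp{x}^{-1}$ is uniformly bounded
in the remaining annulus. There we conclude by Lemma~\ref{lem:free} and the
identity $R_V=R_0-R_0VR_0+R_0VR_VVR_0$. This proves \eqref{eq:res}.

By \eqref{eq:res} and Weyl's theorem, the spectrum of $H_V$ is $[0,\infty)$ and is
purely absolutely continuous. Letting $z\uparrow0$ in \eqref{eq:res} gives
$r^{-4}\leq\Lambda H_V$, so $H_V+W$ is well defined as a form sum. Its similarity
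to $H_V$ is Kato's theorem on smooth perturbations~\cite[Thm.~1.5]{Kato66},
applied to the factorisation $W=(r^2W)r^{-2}$.
\end{proof}

\section{Non-self-adjoint setting}\label{sec:nsa}
In this section $V$ is bounded, complex-valued and satisfies \eqref{eq:Kato}, and
\[
 H_Vu=u,\qquad 0\neq u\in H^4(\R^d).
\]
We write $p:=P-1$ and $\cK:=\overline{\cE(u)}$, and we let $\Omega$ be the
interior of $\cE(u)$. We need two results of Herbst and Skibsted, which we state
in our terminology.

\begin{lemma}\label{lem:HS}
\textup{(a)} The origin belongs to $\Omega$.
\textup{(b)} If $\cK\neq\R^d$, then a critical pair is attached to $\cK$ at every
boundary point.
\end{lemma}

\begin{proof}
Since $1$ is not a critical value of $P$, part (a) is \cite[Thm.~1.1]{HS1}.
Part (b) is \cite[Thm.~3.4]{HS2}. In the notation of these papers we take $V_1=0$
and $V_2=V$; only $V_1$ is required to be real (see \cite[Rem.~1.6]{HS1} and
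\cite[Sec.~1]{HS2}).
\end{proof}

We must also exclude super-exponential decay. In \cite[Thms.~1.4, 1.5]{HS1} this
is done for $V=O(|x|^{-2-\delta})$, and for $V=O(|x|^{-1-\delta})$ in the case of
the bilaplacian. We use their weight, together with Euler's identity, to reach
\eqref{eq:Kato}.

\begin{lemma}\label{lem:super}
One has $\cK\neq\R^d$.
\end{lemma}

\begin{proof}
Otherwise $e^{\sigma|x|}u\in L^2$ for all $\sigma$, and by elliptic regularity the
same holds for the derivatives of $u$ of order at most four.

We recall the inequality of Tr\`eves~\cite{Treves} (see also
\cite[Sec.~28.2]{Hor}). If $\Phi$ is a real quadratic polynomial with
$\Phi''\geq\nu I$, $\nu>0$, and $w\in H^4$ has compact support, then
\begin{equation}\label{eq:Treves}
 \sum_{|\alpha|\leq4}\nu^{|\alpha|}\|e^\Phi p^{(\alpha)}(D)w\|^2
 \leq C\|e^\Phi p(D)w\|^2 ,
\end{equation}
where $p^{(\alpha)}:=\partial^\alpha p$ and $C$ depends only on $d$. For large
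$\sigma$ put
\[
 \varphi:=\sigma(\jp{x}-\jp{x}^{6/7}),\qquad
 b:=\sigma\jp{x}^{-8/7},\qquad \ell:=\sigma^{-1/3}\jp{x}^{2/3}.
\]
With constants independent of $\sigma$, as they will be below, we have
\[
 |\nabla\varphi|\leq\sigma,\quad \varphi''\geq\tfrac6{49}bI,\quad
 |\varphi'''|\leq C\ell^{-3},\quad |\nabla\ell|\leq\sigma^{-1/3},\quad
 \ell^{-2}\leq\sigma^{-1/3}b .
\]
Choose a partition of unity $\{\chi_k\}$ subordinate to boundedly overlapping
balls $B(x_k,\ell(x_k))$, with $|\partial^\alpha\chi_k|\leq C\ell^{-|\alpha|}$
\cite[Sec.~1.4]{Hor}. On each ball, $b$ is comparable to $b(x_k)$, and $\varphi$
differs by $O(1)$ from its second-order Taylor polynomial at $x_k$. Set
\[
 E(w)^2:=\sum_{|\alpha|\leq4}\|b^{|\alpha|/2}e^\varphi p^{(\alpha)}(D)w\|^2 .
\]
From \eqref{eq:Treves} and the Leibniz formula we get
\[
 E(u)^2\leq C\sum_kE(\chi_ku)^2\leq C\sum_k\|e^\varphi p(D)(\chi_ku)\|^2
 \leq C\|e^\varphi p(D)u\|^2+C\sigma^{-1/3}E(u)^2 .
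\]
As $p(D)u=-Vu$, it follows for large $\sigma$ that
\begin{equation}\label{eq:upper}
 E(u)\leq C\|\jp{x}^{-1}e^\varphi u\| .
\end{equation}

We bound $E(u)$ from below in two ways. The terms with $|\alpha|=4$ give
\begin{equation}\label{eq:low1}
 \|\jp{x}^{-16/7}e^\varphi u\|\leq C\sigma^{-2}E(u).
\end{equation}
Next let $m:=\jp{x}^{-4/7}e^\varphi$, so that $|\nabla m|\leq2\sigma m$. Interior
elliptic estimates on balls of radius $1/\sigma$ give
\[
 \|m\nabla u\|\leq C\big(\sigma\|mu\|+\sigma^{-3}\|mP(D)u\|\big)\leq C\sigma\|mu\|.
\]
By Euler's identity, $u=\frac14\sum_jD_j(\partial_jp)(D)u-p(D)u$. We multiply by
$m^2\bar u$, integrate by parts and divide by $\|mu\|$. This yields
\begin{equation}\label{eq:low2}
 \|mu\|\leq C\sigma\sum_j\|m(\partial_jp)(D)u\|+\|mp(D)u\|\leq C\sigma^{1/2}E(u).
\end{equation}
Finally, by H\"older's inequality and \eqref{eq:upper}--\eqref{eq:low2},
\[
 \|\jp{x}^{-1}e^\varphi u\|
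 \leq\|mu\|^{3/4}\|\jp{x}^{-16/7}e^\varphi u\|^{1/4}
 \leq C\sigma^{-1/8}\|\jp{x}^{-1}e^\varphi u\| .
\]
For large $\sigma$ this forces $u=0$, a contradiction.
\end{proof}

\subsection{Exact decay rates: Proof of Theorem~\ref{thm:decay}}
To apply Proposition~\ref{prop:rigid} it remains to establish stability. For
exponentially decaying potentials we use division of Fourier--Laplace transforms,
as in the Rellich-type arguments of~\cite{Hor73,KV}, but only in a thin layer
around $\cK$.

For an open convex set $O\subset\R^d$, let $T(O):=\R^d+iO$. The transform
$\hat w(\zeta):=\int e^{-i\zeta\cdot x}w(x)\,dx$ maps the functions $w$ such that
$e^{\eta\cdot x}w\in L^2$ for all $\eta\in O$ bijectively onto the holomorphic
functions on $T(O)$ whose $L^2$ norms over $\R^d+i\eta$ are locally bounded in
$\eta\in O$ \cite[Ch.~III, Thm.~2.3]{SW}.

\begin{lemma}\label{lem:exp}
Suppose that $V$ decays exponentially, and let $\eta\in\partial\cK$. Then a stable
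critical pair $(\zeta,\omega)$ is attached to $\cK$ at $\eta$, and it can be
chosen so that
\begin{equation}\label{eq:N}
 \text{some neighbourhood of $\zeta$ in $\Sigma$ does not meet $T(\Omega)$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $|V|\leq Ce^{-\delta|x|}$, $f:=-Vu$ and $\Omega_\delta:=\Omega+B(0,\delta)$.
Then $\hat f$ is holomorphic on $T(\Omega_\delta)$ and equals $p\hat u$ on
$T(\Omega)$. Let $\Pi$ be the union of those connected components of
$\Sigma\cap T(\Omega_\delta)$ on which $\hat f$ is not identically zero. This set
is open in $\Sigma$ and closed in $T(\Omega_\delta)$. By the identity theorem it
does not meet $T(\Omega)$. Since $\nabla p\neq0$ on $\Sigma$, the quotient
$\hat f/p$ is holomorphic on $T(\Omega_\delta)\setminus\Pi$.

Suppose that no point of $\Pi$ has imaginary part $\eta$. By \eqref{eq:ell} and
compactness, $\Pi$ misses $T(B)$ for some ball $B\subset\Omega_\delta$ centred at
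$\eta$. Again by \eqref{eq:ell}, the $L^2$ norms of $\hat f/p$ over
$\R^d+i\eta'$ are locally bounded for $\eta'\in B$. So $\hat f/p=\hat w$ on $T(B)$
for some $w$, and $w=u$ because $B$ meets $\Omega$. Then $B\subset\cE(u)$, which
contradicts $\eta\in\partial\cK$. Hence there is $\zeta\in\Pi$ with
$\Im\zeta=\eta$, and it satisfies \eqref{eq:N}.

Let $L:=\{\Im z:z\in\C^d,\ \nabla P(\zeta)\cdot z=0\}$. The affine space $\eta+L$
misses $\Omega$. Otherwise, by convexity, a curve in $\Sigma$ starting from
$\zeta$ with a suitable velocity would immediately enter $T(\Omega)$. By the
separation theorem, $\cK$ has an outer unit normal $\omega\perp L$ at $\eta$. The
complex linear form $z\mapsto\omega\cdot z$ is then real on the complex hyperplane
$\{\nabla P(\zeta)\cdot z=0\}$, so it vanishes there. Thus $(\zeta,\omega)$ is a
critical pair attached at $\eta$.

Finally, let $v\in\omega^\perp$. Since
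$\nabla P(\zeta)\cdot\eta=4\,\omega\cdot\eta/\kappa\neq0$, there is a holomorphic
function $t(s)$ near $s=0$ with $t(0)=0$ and $\zeta+sv+t(s)\eta\in\Sigma$.
Differentiating, we find
\[
 t'(0)=0,\qquad t''(0)=-\frac{\kappa\,P''(\zeta)[v,v]}{4\,\omega\cdot\eta}.
\]
For real $s$ the imaginary part of $\zeta+sv+t(s)\eta$ is $(1+\Im t(s))\eta$. By
\eqref{eq:N} we must have $\Im t(s)\geq0$ for small real $s$. Hence
$\Im t''(0)\geq0$, which is \eqref{eq:stable}.
\end{proof}

For slowly decaying potentials, $\hat f$ need not extend beyond $T(\Omega)$. We
then derive stability from the convexity of $\cK$.

\begin{lemma}\label{lem:slow}
Suppose that \eqref{eq:ns} holds. Then a stable critical pair is attached to $\cK$
at every boundary point.
\end{lemma}

\begin{proof}
By \eqref{eq:ell}, the set of boundary points with this property is closed. It
suffices to find one in a given non-empty relatively open set
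$O\subset\partial\cK$.

By \eqref{eq:ns} we have $|\nabla P(\zeta)|\geq c|\zeta|^3$. The fibres of
$\nabla P\colon\C^d\to\C^d$ are therefore compact algebraic sets, hence finite. If
$(\zeta,\omega)$ is a critical pair, a non-zero multiple of $\zeta$ lies in the
fibre over $\omega$, and a complex line through the origin meets $\Sigma$ in at
most four points. So each $\omega$ belongs to finitely many critical pairs. The
set of critical pairs is semialgebraic. By cell decomposition~\cite[Ch.~7]{vdD},
it is a finite union of graphs of $C^1$ maps $\zeta_j\colon U_j\to\Sigma$, where
the $U_j$ are $C^1$ submanifolds of $\Sph$.

Let $Y_j$ be the Borel set of those $\omega\in U_j$ for which
$(\zeta_j(\omega),\omega)$ is attached to $\cK$ at a point of $O$. By
Lemma~\ref{lem:HS}, the sets $\Im\zeta_j(Y_j)$ cover $O$, which has positive
$(d-1)$-dimensional Hausdorff measure. Hence some $Y_j$ has positive measure, and
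the corresponding $U_j$ is open in $\Sph$.

Let $\omega\in Y_j$ be a density point, and put $\zeta:=\zeta_j(\omega)$ and
$Z:=d\zeta_j(\omega)$. From the definition of outer normals,
\[
 (\omega'-\omega)\cdot\Im\big(\zeta_j(\omega')-\zeta_j(\omega)\big)\geq0,
 \qquad\omega'\in Y_j .
\]
A density point can be approached within $Y_j$ from every tangent direction, so
\begin{equation}\label{eq:mono}
 v\cdot\Im(Zv)\geq0\qquad\text{for all }v\in\omega^\perp .
\end{equation}
Differentiating $P(\zeta_j)=1$ and \eqref{eq:crit} along $U_j$, we obtain
\[
 \omega\cdot Zv=0,\qquad \kappa\,P''(\zeta)[Zv,v']=4\,v\cdot v',
 \qquad v,v'\in\omega^\perp .
\]
In a real orthonormal basis of $\omega^\perp$, regard $Z$ as a complex square
matrix, and let $S$ be the symmetric matrix of $\kappa P''(\zeta)$. Then $SZ=4I$.
Thus $Z$ is symmetric, and \eqref{eq:mono} says that $\Im Z\geq0$. It follows that
\[
 \Im S=-\tfrac14S^*(\Im Z)S\leq0,
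\]
so $(\zeta,\omega)$ is stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Replacing $u(x)$ by $u(\lambda^{-1/4}x)$ and $V(x)$ by
$\lambda^{-1}V(\lambda^{-1/4}x)$, we may assume that $\lambda=1$. By
Lemmas~\ref{lem:HS} and~\ref{lem:super}, the closed convex set $\cK$ has $0$ in
its interior and differs from $\R^d$. By Lemma~\ref{lem:exp} or
Lemma~\ref{lem:slow}, a stable critical pair is attached to it at every boundary
point. Proposition~\ref{prop:rigid} gives $\cK=\cB$.
\end{proof}

\subsection{Absence of positive eigenvalues: Proof of Theorems~\ref{thm:dich}
and~\ref{thm:kato}}

\begin{proof}[Proof of Theorem~\ref{thm:kato}]
If $H_V$ had a positive eigenvalue, $\cB$ would be convex by
Theorem~\ref{thm:decay}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
Clearly (ii) implies (iii), and (iii) implies (i) by Theorem~\ref{thm:exist}.
Suppose that (i) holds and that $H_V$ has a positive eigenvalue for some
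exponentially decaying $V$. We may assume that the eigenvalue is $1$. By
Theorem~\ref{thm:decay}, $\cK=\cB$ is convex and $\Omega=\{P<1\}$.

By (i), there are $\eta\in\cS$ and $v\in\R^d\setminus\{0\}$ with
$\nabla P(\eta)\cdot v=0$ and $P''(\eta)[v,v]=0$. Thus
$P(\eta+sv)=1+c_3s^3+P(v)s^4$. A tangent line to the convex body $\cB$ does not
enter its interior, so $c_3=0$. By homogeneity,
\begin{equation}\label{eq:flat}
 P(t\eta+sv)=t^4+P(v)s^4,\qquad s,t\in\C .
\end{equation}
Let $(\zeta,\omega)$ be the pair given by Lemma~\ref{lem:exp} at $\eta$. Since
$\omega$ is parallel to $\nabla P(\eta)$, Lemma~\ref{lem:tilt} shows that
$\zeta=i\eta$. But by \eqref{eq:flat} the points
\[
 sv+i\big(1-P(v)s^4\big)^{1/4}\eta
\]
belong to $\Sigma\cap T(\Omega)$ for small $s>0$, and they tend to $i\eta$ as
$s\to0$. This contradicts \eqref{eq:N}. Hence (i) implies (ii).
\end{proof}

\begin{thebibliography}{99}

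\bibitem{Agmon}
S.~Agmon. Spectral properties of Schr\"odinger operators and scattering theory.
\emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 2:151--218, 1975.

\bibitem{CFK}
L.~Cossetti, L.~Fanelli, and D.~Krej\v{c}i\v{r}\'ik. Uniform resolvent estimates
and absence of eigenvalues of biharmonic operators with complex potentials.
arXiv:2309.06823, 2023.

\bibitem{Cuenin}
J.-C. Cuenin. Embedded eigenvalues of generalized Schr\"odinger operators.
arXiv:1709.06989, 2017.

\bibitem{vdD}
L.~van~den Dries. \emph{Tame topology and o-minimal structures}. Cambridge
University Press, 1998.

\bibitem{FSWY}
H.~Feng, A.~Soffer, Z.~Wu, and X.~Yao. Decay estimates for higher-order elliptic
operators. \emph{Trans. Amer. Math. Soc.}, 373:2805--2859, 2020.

\bibitem{FH}
R.~Froese and I.~Herbst. Exponential bounds and absence of positive eigenvalues
for $N$-body Schr\"odinger operators. \emph{Comm. Math. Phys.}, 87:429--447, 1982.

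\bibitem{HS1}
I.~Herbst and E.~Skibsted. Decay of eigenfunctions of elliptic PDE's, I.
\emph{Adv. Math.}, 270:138--180, 2015. Numbering as in arXiv:1306.6878.

\bibitem{HS2}
I.~Herbst and E.~Skibsted. Decay of eigenfunctions of elliptic PDE's, II.
\emph{Adv. Math.}, 306:177--199, 2017. Numbering as in arXiv:1504.07128.

\bibitem{Hor73}
L.~H\"ormander. Lower bounds at infinity for solutions of differential equations
with constant coefficients. \emph{Israel J. Math.}, 16:103--116, 1973.

\bibitem{Hor}
L.~H\"ormander. \emph{The analysis of linear partial differential operators
I--IV}. Springer, 1983--1985.

\bibitem{IJ}
A.~D. Ionescu and D.~Jerison. On the absence of positive eigenvalues of
Schr\"odinger operators with rough potentials. \emph{Geom. Funct. Anal.},
13:1029--1081, 2003.

\bibitem{Kato59}
T.~Kato. Growth properties of solutions of the reduced wave equation with a
variable coefficient. \emph{Comm. Pure Appl. Math.}, 12:403--425, 1959.

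\bibitem{Kato66}
T.~Kato. Wave operators and similarity for some non-selfadjoint operators.
\emph{Math. Ann.}, 162:258--279, 1966.

\bibitem{KT}
H.~Koch and D.~Tataru. Carleman estimates and absence of embedded eigenvalues.
\emph{Comm. Math. Phys.}, 267:419--449, 2006.

\bibitem{KV}
P.~Kuchment and B.~Vainberg. On absence of embedded eigenvalues for Schr\"odinger
operators with perturbed periodic potentials. \emph{Comm. Partial Differential
Equations}, 25:1809--1826, 2000.

\bibitem{MY}
H.~Mizutani and X.~Yao. Global Kato smoothing and Strichartz estimates for
higher-order Schr\"odinger operators with rough decay potentials.
arXiv:2004.10115, 2020.

\bibitem{SW}
E.~M. Stein and G.~Weiss. \emph{Introduction to Fourier analysis on Euclidean
spaces}. Princeton University Press, 1971.

\bibitem{Treves}
F.~Tr\`eves. Relations de domination entre op\'erateurs diff\'erentiels.
\emph{Acta Math.}, 101:1--139, 1959.

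\end{thebibliography}
\end{document}
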